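\documentclass[leqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{{\mathbb R}}
\def\PP{{\mathbb P}}
\def\EE{{\mathbb E}}
\def\cN{{\mathcal N}}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\eps{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title[Solitary wave vs. genetic draft]{Replicator equations with recombination in finite populations: solitary wave vs. genetic draft}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the replicator equation with linear fitness and communal recombination at rate $r$, together with the corresponding Moran model of $N$ individuals. A change of unknown, performed clone by clone, reduces both to a scalar Volterra equation. In the infinite population, compactly supported data converge to a Gaussian solitary wave. In the finite population, this wave is interrupted by giant clones on the time scale $T_N=r^{-2}\ell\,e^{r\ell+r^2/2}$, where $\ell=\sqrt{2\log N}$. We prove that, on this scale, the genealogy converges to a $\Lambda$-coalescent, which we identify, that the speed of the wave is reduced by $\ell/T_N$, and that its position has L\'evy fluctuations. This establishes the time scale and the power law of \emph{genetic draft} predicted by Rouzine and Coffin and by Neher and Shraiman.
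\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the replicator equation with recombination
\begin{equation}\label{eq}
\partial_t u=(x-\bar u(t))u+r\big(G(x-\bar u(t))-u\big),\quad t>0,\ x\in\R,
\end{equation}
and, mainly, with the finite population that it is meant to describe. Here $u(t,\cdot)$ is the distribution of fitness, $\bar u(t)$ is its mean, $r>0$ is the outcrossing rate, and $G$ is the standard Gaussian density.

The finite population has $N$ individuals, whose mean fitness is denoted by $\bar x(t)$. Each of them also carries a gene at a neutral locus. Given $\gamma\ge0$, the population evolves by two rules.
\begin{itemize}
\item[(S)] For each ordered pair of individuals, with fitnesses $x$ and $x'$, the second is replaced by a copy of the first at rate $(\gamma+(x-x')^+)/N$.
\item[(R)] At rate $rN$, a uniformly chosen individual is replaced by a recombinant of fitness $\bar x+\xi$, where $\xi$ has density $G$. The recombinant inherits its neutral gene from a uniformly chosen parent. All these choices are independent.
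\end{itemize}
Rule (S) is the usual Moran dynamics with selection, as in \cite{YEC}. Rule (R) is \emph{communal recombination} \cite{NSF,NS}: a recombinant is assembled from the gene pool of the whole population. Models of this kind were developed for HIV and other facultatively sexual organisms \cite{RC05}.

\begin{remark}[Units]\label{rem:units}
If $\xi$ has variance $\sigma^2$, one measures fitness in units of $\sigma$ and time in units of $1/\sigma$. This replaces $r$ by $r/\sigma$, so taking $\sigma=1$ is no restriction.
\end{remark}

If the recombination term in \eqref{eq} is replaced by $\partial_{xx}u$, one gets the replicator-mutator equation of \cite{TLK}. Alfaro and Carles \cite{AC} solved it explicitly. They showed that its solutions accelerate or cease to exist, according to the tails of the initial data, and that it has no nonnegative solitary wave. The dynamics is thus driven by fitness classes far too rare to be present in a real population. They also observed that their formulas seem to be lost once a cut-off or noise is added. This leaves the question of what a large but finite population does under linear selection.

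For facultatively sexual populations, a precise answer has been predicted. The fitness distribution should be a Gaussian wave, but the ancestry of the population should be very far from neutral. An exceptionally fit recombinant founds a clone that becomes huge before the wave overtakes it. Such clones, and not genetic drift, should drive the frequencies of neutral alleles, an effect that Gillespie \cite{Gi} named genetic draft. Rouzine and Coffin \cite{RC07} and Neher and Shraiman \cite{NS} found that the relevant time scale should be about
\begin{equation}\label{prediction}
\exp\big(r\sigma^{-1}\sqrt{2\log N}\big),
\end{equation}
instead of $N$. Moreover, according to \cite{NS}, the fluctuations have a power law tail, so that no effective population size can describe them. These arguments are heuristic. In \cite{NS} the allele follows a branching process inside a prescribed Gaussian wave. This approximation fails for the clones that matter, since they reach a frequency of order one and displace the wave.

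On the rigorous side, genealogies with multiple mergers have been obtained for isolated selective sweeps \cite{DS}, and for several asexual models \cite{BBS,Co,Sch}, where the limit is the Bolthausen--Sznitman coalescent predicted in \cite{BDMM}. The analysis of sexual populations with a continuous trait has mostly concerned infinite populations, see e.g.\ \cite{Ra,HM}. To our knowledge, \eqref{prediction} has not been proved in any model.

We prove it for the model (S)--(R), for every $r>0$. We obtain the exact time scale, the limiting genealogy, and the finite-size correction to the speed. The Gaussian profile of a clone in time, and the resulting law of clone sizes, are taken from \cite{NS}. The general picture of a quiet wave disturbed by rare large families is that of \cite{BDMM}, made rigorous for branching Brownian motion in \cite{BBS,Ma}. What we add is the control of the feedback of the clones on the wave. It rests on the fact that an exponential change of unknown, in the spirit of \cite{AC}, survives both recombination and noise.

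The results are stated in Section~\ref{sec:results}, and the change of unknown is carried out in Section~\ref{sec:reductions}. Sections~\ref{sec:infinite} and~\ref{sec:finite} contain the proofs for infinite and finite populations respectively. Section~\ref{sec:summary} sums up.

\section{Main results}\label{sec:results}

We begin with the infinite population. A solution of \eqref{eq} is a family of probability measures, with continuous mean, that satisfies the associated Duhamel formula.

\begin{theorem}[Convergence to the Gaussian wave]\label{th:wave}
Let $u_0$ be a compactly supported probability measure. Then \eqref{eq} has a unique solution with initial data $u_0$. There are $b=b(u_0)\in\R$ and $C,\delta>0$ such that
\[
\|u(t)-G(\cdot-t-b)\|_{TV}+|\bar u(t)-t-b|\le Ce^{-\delta t},\quad t\ge0 .
\]
\end{theorem}

Next we describe the passage of one large clone through this wave. With any function $X$ we associate the kernel
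\begin{equation}\label{K}
K(s,t)=\exp\int_s^t\big(X(s)-X(v)-r\big)\,dv .
\end{equation}
Given $w\ge0$, consider the equation
\begin{equation}\label{passage}
X(t)=r\int_{-\infty}^tK(s,t)X(s)\,ds+(r-t)p(t),\qquad
p(t)=\frac wr\,G(t)\,e^{-\int_{-\infty}^tX}.
\end{equation}
It is the form taken by \eqref{eq} when a Gaussian wave coming from $t=-\infty$ carries one atom. The function $X$ is the displacement of the mean fitness, $p$ is the frequency of the atom, and $w$ measures its size. The share of the population whose neutral gene comes from the atom is the minimal nonnegative solution of
\begin{equation}\label{g}
g(t)=p(t)+r\int_{-\infty}^tK(s,t)g(s)\,ds .
\end{equation}

\begin{proposition}[Passage of a giant clone]\label{prop:passage}
Equation \eqref{passage} has a unique continuous solution on $\R$ such that $X(t)=O(e^{-t^2/4})$ as $t\to-\infty$. The limits
\[
S(w)=\lim_{t\to\infty}X(t),\qquad h(w)=\lim_{t\to\infty}g(t)\in[0,1]
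\]
exist and are continuous in $w$. As $w\to0$, $S(w)=rw+O(w^2)$ and $h(w)=w+O(w^2)$.
\end{proposition}

We define a finite measure $\Lambda$ on $[0,1]$ by
\begin{equation}\label{Lambda}
\int\varphi\,d\Lambda=\int_0^\infty\varphi(h(w))\,h(w)^2\,\frac{dw}{w^2}.
\end{equation}
It depends only on $r$. The values $w\ge w_1>0$ contribute at most $y^2/w_1$ to $\Lambda([0,y])$, so the expansion of $h$ gives
\begin{equation}\label{Lambda0}
\Lambda([0,y])\sim y\quad\text{as }y\to0 .
\end{equation}
Recall the Poisson construction of the $\Lambda$-coalescent \cite{Pi}. At each point $(s,y)$ of a Poisson process of intensity $ds\,y^{-2}\Lambda(dy)$, every block is marked independently with probability $y$, and the marked blocks merge.

From now on, $r$ and $\gamma$ are fixed. The initial fitnesses are arbitrary numbers in a bounded interval that does not depend on $N$. We put
\[
\ell=\sqrt{2\log N},\qquad T_N=\frac{\ell}{r^2}\,e^{r\ell+r^2/2}.
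\]
Our main result is the following.

\begin{theorem}[Genetic draft]\label{th:genealogy}
Fix $t_*>0$ and sample $k$ individuals uniformly at time $t_*T_N$. For $0\le s\le t_*$, let $\Pi^N(s)$ be the partition of the sample according to the ancestor of the neutral gene at time $(t_*-s)T_N$. As $N\to\infty$, the finite-dimensional distributions of $\Pi^N$ converge to those of the $\Lambda$-coalescent started from $k$ singletons.
\end{theorem}

\begin{corollary}[Neutral alleles]\label{cor}
Give each initial individual a neutral allele, independently, with probability $f_0$. Then the frequency $f^N(tT_N)$ of the allele converges in law to the value at time $t$ of the $\Lambda$-Wright--Fisher jump process started from $f_0$. In particular,
\[
\EE\big[f^N(tT_N)(1-f^N(tT_N))\big]\longrightarrow f_0(1-f_0)\,e^{-\Lambda([0,1])t}.
\]
\end{corollary}

Indeed, Theorem~\ref{th:genealogy} shows that the $k$-th moment of $f^N(tT_N)$ converges to $\EE f_0^{\#\Pi(t)}$, where $\#\Pi(t)$ is the number of blocks of the limit. By duality \cite{BL}, these are the moments of that process.

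The time $T_N$ has the exponential factor \eqref{prediction}. By \eqref{Lambda0}, the limit has no Kingman component, and events that replace a fraction larger than $y$ of the population occur at a rate equivalent to $1/y$ for small $y$. This is the power law of \cite{NS}, and it is shared by the Bolthausen--Sznitman coalescent. The law of the large mergers, on the other hand, is given by the nonlinear equation \eqref{passage}.

The same clones govern the motion of the wave.

\begin{theorem}[Shape, speed and fluctuations]\label{th:speed}
For each $t>0$, the empirical distribution of fitness at time $tT_N$, centered at its mean, converges in probability to the standard Gaussian law in Kolmogorov distance. Let $b_N$ be the constant of Theorem~\ref{th:wave} for the initial empirical measure. Then the finite-dimensional distributions of
\[
\bar x(tT_N)-tT_N+\ell\,t-b_N,\quad t>0,
\]
converge to those of a L\'evy process without Gaussian part. Its L\'evy measure is the image of $w^{-2}dw$ under $S$, restricted to $\R\setminus\{0\}$.
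\end{theorem}

Thus, in a time $T_N$, the finite population falls behind the infinite one by $\sqrt{2\log N}$, which is the lead of its fittest individuals. In the units of Remark~\ref{rem:units}, the time scale and the speed observed on this scale are
\[
\frac{\sigma\ell}{r^2}\exp\Big(\frac{r\ell}\sigma+\frac{r^2}{2\sigma^2}\Big)
\qquad\text{and}\qquad
\sigma^2-(1+o(1))\,r^2\exp\Big(-\frac{r\ell}\sigma-\frac{r^2}{2\sigma^2}\Big).
\]

\begin{remark}[Scope]
As in the analytical part of \cite{NS}, the variance of the recombinants is a parameter of the model. Simulations in \cite{NS} indicate the same time scale for the infinitesimal model, in which a recombinant inherits part of the fitness of its parent. Our proof does not cover that model. Nor do we treat the stationary regime at fixed $N$.
\end{remark}

\section{Algebraic reductions}\label{sec:reductions}

\subsection{Growth of a clone}
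Put $X(t)=\bar u(t)-t$. Consider individuals born at time $s$ with fitness $\bar u(s)+\xi$. At time $t=s+a$, their number has been multiplied by
\begin{equation}\label{growth}
\exp\int_s^t\big(\bar u(s)+\xi-\bar u(v)-r\big)\,dv=K(s,t)\,e^{\xi a-a^2/2}.
\end{equation}
Since $e^{\xi a-a^2/2}G(\xi)=G(\xi-a)$, the Duhamel formula for \eqref{eq} reads
\begin{equation}\label{duhamel}
u(t,dx)=\Big(r\int_0^tK(s,t)\,G(x-t-X(s))\,ds\Big)dx+e^{tx-rt-t^2/2-\int_0^tX}u_0(dx).
\end{equation}
The recombinants born at a given time therefore form a Gaussian wave of speed one, and only the weights of these waves are unknown.

\subsection{A scalar equation}
We treat two kinds of data together:
\begin{itemize}
\item[(I)] $\alpha=0$, \ $q(t)=e^{-rt-t^2/2}\int e^{tx}u_0(dx)$, \ $\beta=r+q'/q$;
\item[(II)] $\alpha=-\infty$, \ $q=wG/r$, \ $\beta(t)=r-t$.
\end{itemize}
In both cases $\beta(t)+t$ is bounded and $\beta'\ge-1$. In case (I), this is because $\beta+t$ and $\beta'+1$ are the mean and the variance of a tilt of $u_0$. Put $p(t)=q(t)\exp(-\int_\alpha^tX)$ and consider
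\begin{equation}\label{volterra}
X=\Phi X,\qquad \Phi X(t):=r\int_\alpha^tK(s,t)X(s)\,ds+\beta(t)p(t).
\end{equation}
In case (II) this is \eqref{passage}. In case (I) it is the first moment of \eqref{duhamel}.

Let $\tilde X$ be another function, and let $\Delta=|X-\tilde X|$. Then
\[
|K-\tilde K|(s,t)\le\max(K,\tilde K)\Big((t-s)\Delta(s)+\int_s^t\Delta\Big),\qquad
|p-\tilde p|(t)\le\max(p,\tilde p)\int_\alpha^t\Delta .
\]
Suppose that $X$, $\tilde X$, $\beta p$, $\beta\tilde p$ are bounded and that both kernels are $O(e^{-\delta(t-s)})$. It follows that
\begin{equation}\label{lip}
|\Phi X-\Phi\tilde X|(t)\le C\int_\alpha^t|X-\tilde X|,
\end{equation}
where $C$ depends only on $r$ and on these bounds.

\subsection{A dissipative quantity}\label{sub:diss}
Let $X$ be any locally bounded function, not necessarily a solution of \eqref{volterra}. Define
\[
\nu_t=r\int_\alpha^tK(s,t)\,\delta_{X(s)}\,ds .
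\]
Let $m$ be the mass of $\nu_t$ and $Y$ its mean, and put
\[
D=X-Y,\qquad\Theta=\int(y-Y)^2\,\nu_t(dy).
\]
From $\partial_t\nu_t=(y-X-r)\nu_t+r\delta_{X}$ we get
\[
mY'=\Theta+rD,\qquad \Theta'=\int(y-Y)^2(y-X-r)\,\nu_t(dy)+rD^2 .
\]
Hence, at any time $t$ such that $X(s)\le X(t)+r-\delta$ for all $s$ in the range of integration,
\begin{equation}\label{diss}
\Theta'\le-\delta\Theta+rD^2,\qquad mY'=\Theta+rD .
\end{equation}
We shall also use the moving lower limit $t-10\ell$ in place of $\alpha$. This adds a negative term to $\Theta'$, so the inequality in \eqref{diss} still holds. It adds $-rK(t-10\ell,t)(X(t-10\ell)-Y)$ to $mY'$.

Now let $X$ solve \eqref{volterra}. We have $p'=(\beta-X-r)p$, and therefore $(m+p)'=(X+r)(1-m-p)$. It follows that $m+p=1$; in case (II), note that $(1-m-p)e^{rt+\int^tX}$ is constant and vanishes at $-\infty$. So $X(t)$ is the mean of the probability measure $\nu_t+p\delta_\beta$, and $mD=p(\beta-X)$. Differentiating \eqref{volterra} gives
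\begin{equation}\label{fisher}
X'=V+p(\beta-X)^2+p\beta',\qquad V:=\int(y-X)^2\,\nu_t(dy).
\end{equation}
In particular $X'\ge V-p$.

\section{Proofs for the infinite population}\label{sec:infinite}

We need estimates that are uniform in the data.

\begin{proposition}\label{prop:uniform}
Let $M>0$. There are $A,B,C>0$ and $\delta\in(0,r/4]$ with the following property. If $\operatorname{supp}u_0\subset[-M,M]$ in case {\rm(I)}, or $w\le M$ in case {\rm(II)}, then \eqref{volterra} has a unique global solution (with $X=O(e^{-t^2/4})$ at $-\infty$ in case {\rm(II)}). It has a limit $b$ at $+\infty$, and
\begin{itemize}
\item[(a)] $|X|\le B/3$ and $p(t)\le Ce^{-t^2/4}$; in case {\rm(II)}, $|X(t)|\le Ce^{-t^2/4}$ for $t\le0$;
\item[(b)] $X(s)\le X(t)+r-3\delta$ whenever $s\le t$ and $|t|\ge A$;
\item[(c)] $|X(t)-b|+V(t)\le Ce^{-2\delta t}$ for $t\ge0$.
\end{itemize}
\end{proposition}

\begin{proof}
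\emph{Step 1: local theory.} In case (II), consider the continuous functions on $(-\infty,-A_0]$, with the norm $\sup e^{t^2/4}|X|$. By \eqref{lip} and $\int_{-\infty}^te^{-s^2/4}ds\le2e^{-t^2/4}/|t|$, the map $\Phi$ is a contraction of the unit ball if $A_0$ is large. Its fixed point is Lipschitz in $w$. In case (I), put $A_0=0$. In both cases, \eqref{lip} and Gronwall's lemma give uniqueness, and a $C^1$ continuation beyond $-A_0$ as long as $X$ stays bounded. On bounded intervals the solution is Lipschitz in $w$, and continuous in $u_0$ for the weak topology.

\emph{Step 2: bounds.} The value $X(t)$ is an average of earlier values and of $\beta(t)$. So $X$ never exceeds the larger of $\sup_{t\le-A_0}X$ and $\sup_{t\ge-A_0}\beta$. Since $X'\ge-p\ge-1$, the solution is global. From $m\le1$ we get, for $t\ge1-A_0$,
\[
e^{\int_\alpha^tX}\ge r\int_{-A_0}^{1-A_0}e^{\int_\alpha^sX+(X(s)-r)(t-s)}\,ds\ge ce^{-C|t|}.
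\]
Hence $p\le Ce^{-t^2/4}$. The function $X+\int_\alpha^tp$ is nondecreasing and bounded above. This proves (a), the existence of $b$, and
\begin{equation}\label{almost}
\int^\infty V\,dt<\infty,\qquad X(s)\le X(t)+\int_s^tp\quad(s\le t).
\end{equation}

\emph{Step 3: $\sup X<b+r$.} Suppose that $X(s_*)\ge b+r$ for some $s_*$. For large $t$ and $s\in[s_*,s_*+1/t]$ we have $X(s)-r\ge b-C/t$. By \eqref{almost}, $X(v)-b\le\int_v^\infty p$, which is integrable in $v$ at $+\infty$. Therefore $K(s,t)\ge c>0$ for these $s$. So $\nu_t$ has mass at least $c/t$ at distance at least $r/2$ from $X(t)$. This gives $V(t)\ge c/t$, which contradicts \eqref{almost}.

Thus $X<b+r$ everywhere. Now $X\to b$ at $+\infty$, and in case (II) $X$ is nondecreasing near $-\infty$ by \eqref{fisher}. Hence $\sup X<b+r$.

\emph{Step 4: uniformity.} For given data, choose $\delta\le r/4$ with $\sup X\le b+r-6\delta$. Then choose $A$ such that $X(A)\ge b-\delta$, and such that $\int_A^\infty p\le\delta$ for all admissible data. For all nearby data, $\sup_{s\le A}X(s)\le X(A)+r-4\delta$. By \eqref{almost}, (b) then holds for $t\ge A$. The set of data is compact, so finitely many such neighborhoods cover it. For $t\le-A$, (b) follows from (a) after increasing $A$.

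Increasing $A$ again, we have $m\ge1/2$ and $|D|\le Ce^{-t^2/5}$ for $t\ge A$. Then \eqref{diss}, with $3\delta$ in place of $\delta$, gives $\Theta+|Y'|\le Ce^{-2\delta t}$. Since $V=\Theta+mD^2$, (c) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:wave}]
Any solution of \eqref{eq} gives a solution of \eqref{volterra}. Conversely, since $m+p=1$, a solution of \eqref{volterra} defines through \eqref{duhamel} a probability measure with mean $t+X(t)$. Its distance in total variation to $G(\cdot-t-b)$ is at most $2p+\int|y-b|\,\nu_t(dy)$. This is $O(e^{-\delta t})$ by Proposition~\ref{prop:uniform}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:passage}]
Let $w\le M$. For $w=0$ the solution is $X\equiv0$, so Step 1 gives $|X|\le Cwe^{-t^2/4}$ on $(-\infty,A]$. Also $p\le Cwe^{-t^2/4}$ everywhere. Using \eqref{diss} for $t\ge A$, we find $|X|\le Cw$ and $V\le Cw^2e^{-2\delta|t|}$ on $\R$. Integrating \eqref{fisher} gives
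\[
S(w)=\frac wr\int G(t)\big((r-t)^2-1\big)\,dt+O(w^2)=rw+O(w^2).
\]
Since $m+p=1$, the iteration of \eqref{g} starting from $0$ stays in $[0,1]$. Since $K$ is bounded, it also gives $g\le Cwe^{-t^2/5}$ for $t\le0$. Differentiating \eqref{g},
\[
(g-p)'=rp+r\int_{-\infty}^t\big(X(s)-X(t)\big)K(s,t)g(s)\,ds .
\]
The last term is at most $Cwe^{-\delta|t|}\sup_{s\le t}g(s)$ in absolute value. By Gronwall's lemma $g\le Cw$, and hence
\begin{equation}\label{gbounds}
|g'(t)|\le Ce^{-\delta|t|},\qquad h(w)=r\int p\,dt+O(w^2)=w+O(w^2).
\end{equation}
Finally, $X(t)$ and $g(t)$ are continuous in $w$, and they converge as $t\to\infty$ uniformly in $w\le M$. So $S$ and $h$ are continuous.
\end{proof}

\section{Proofs for the finite population}\label{sec:finite}

Fix $t_*>0$ and put $T=t_*T_N$. Let $M$ be so large that the initial fitnesses lie in $[-M,M]$, and take $A,B,\delta$ from Proposition~\ref{prop:uniform}. We shall let $M\to\infty$ at the very end. Unless stated otherwise, the constants $c,C>0$ may depend on $r,\gamma,t_*,M$. We assume that $N$ is large, and we write w.h.p.\ for ``with probability tending to one''. Note that $T=e^{O(\ell)}=N^{o(1)}$.

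We now put $X(t)=\bar x(t)-t$, define $K$ by \eqref{K}, and write $t^-=\max(t-10\ell,0)$. At a birth time, the state of the population is understood just before the birth.

\subsection{Clones}
Each initial individual and each recombinant founds a \emph{clone}, which consists of the founder and its descendants through rule (S). Clone $i$ has a birth time $\tau_i$, a fitness $x_i=\bar x(\tau_i)+\xi_i$, and a frequency $z_i(t)$. For the recombinants, the points $(\tau_i,\xi_i)$ form a Poisson process of intensity $dt\,\cN(d\xi)$, where $\cN(d\xi)=rNG(\xi)\,d\xi$.

The net growth rate per capita of clone $i$ is $x_i-\bar x-r$. Put
\[
\omega_i(t)=\exp\int_{\tau_i}^t(x_i-\bar x-r),\qquad W_i(t)=Nz_i(t)/\omega_i(t).
\]
Then $W_i(\cdot)$ is a local martingale starting from $1$. Introduce
\[
\zeta(\xi)=\frac{r\sqrt{2\pi}}N\,e^{(\xi-r)^2/2},\qquad\zeta_i=\zeta(\xi_i),\qquad t_i=\tau_i+\xi_i-r .
\]
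By \eqref{growth},
\begin{equation}\label{omega}
\frac{\omega_i(t)}N=\frac{\zeta_i}r\,G(t-t_i)\exp\Big(-\int_{\tau_i}^t\big(X-X(\tau_i)\big)\Big).
\end{equation}
A clone is \emph{ordinary} if $\xi_i\le2\ell/3$; the initial clones are ordinary. Any other clone is \emph{giant} if $\zeta_i\ge\ell^{-50}$, and \emph{minor} otherwise. For $\xi>2\ell/3$,
\begin{equation}\label{intensity}
\zeta\,\cN(d\xi)=r^2e^{r^2/2-r\xi}\,d\xi,\qquad
\cN(d\xi)=\frac{r^2e^{r^2/2-r\xi}}{\xi-r}\,\frac{d\zeta}{\zeta^2}.
\end{equation}
The last fraction in $\xi$ is decreasing, and it equals $(1+o(1))/T_N$ uniformly for $\ell^{-50}\le\zeta\le\ell$. The density of $\zeta^2\cN$ in $\xi$ has logarithmic derivative $\xi-2r\ge\ell/2$. Hence
\begin{equation}\label{second}
T\int_{\xi>2\ell/3,\ \zeta\le\eps}\zeta^2\,d\cN\le C\eps\qquad(\ell^{-50}\le\eps\le1).
\end{equation}
We label the giants $j=1,2,\dots$ in order of birth, and we put $\tau_0=t_0=0$. Let
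\[
P(t)=e^{-2r\ell/3}+\sum_{i\text{ minor},\ t-20\ell\le\tau_i\le t}\zeta_i .
\]

\begin{lemma}[Births]\label{lem:births}
W.h.p.\ the births in $[0,T]$ have the following properties.
\begin{itemize}
\item[(i)] All $|\xi_i|\le2\ell$. There are at most $N^{3/5}$ minor clones and at most $\ell^{51}$ giants, and all giants have $\zeta_j\le\ell$. The birth times of the giants are at distance at least $\ell^4$ from each other, from $0$ and $T$, and from any fixed number of prescribed times.
\item[(ii)] $\sup P\le\ell^{-20}$, \ $\int_0^TP^2\le\ell^{-48}$, \ and $\sum_{\text{\rm minor}}\zeta_i^2\le\ell^{-49}$.
\item[(iii)] The sum of $N^{-1}e^{(\xi_i-\delta)^2/2}$ over the minor clones born within $2\ell^3$ of some $\tau_j$, $j\ge0$, is at most $e^{-\delta\ell/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from first moments, since $\PP(\xi>\kappa\ell)\le N^{-\kappa^2}$ for $\kappa>0$ and the giants are born at rate $O(\ell^{50}/T)$. By \eqref{intensity} and \eqref{second}, $P(t)$ has mean $O(\ell e^{-2r\ell/3})$ and variance $O(\ell^{-49}/T)$. Chebyshev's inequality on $O(T/\ell)$ intervals of length $20\ell$ bounds $\sup P$. The rest of (ii) follows from Markov's inequality. So does (iii), because minor and giant births are independent and $\int_{2\ell/3}^\infty N^{-1}e^{(\xi-\delta)^2/2}\,d\cN=O(e^{-2\delta\ell/3})$.
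\end{proof}

\subsection{Martingale estimates}
Consider the condition
\begin{equation}\tag{H1}
|X(s)-X(t)|\le B\quad\text{for }t^-\le s\le t .
\end{equation}
Let $\theta$ be the first time at which (H1) fails, a living clone reaches age $10\ell$, a birth has $|\xi_i|>2\ell$, or $t=T$. Before $\theta$, all fitnesses are within $13\ell$ of the mean. So $X$ has jumps $O(\ell/N)$, and each individual takes part in events at rate at most $C\ell$, with $C$ independent of $M$.

Let $\varphi_i$ be predictable weights. The martingale part of $\sum\varphi_iNz_i$ then has jumps at most $2\max|\varphi_i|$. Its bracket grows at rate at most
\begin{equation}\label{bracket}
C\ell\sum\varphi_i^2Nz_i,
\end{equation}
plus $2\int\varphi^2d\cN$ if newborn clones enter the sum. We use Freedman's inequality \cite[Lemma~2.1]{vdG}: a martingale starting from $0$, with jumps at most $\kappa$ and bracket at most $v$, reaches absolute value $y$ with probability at most $2\exp(-y^2/(2v+2\kappa y))$.

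For a minor or giant clone born before $\theta$, define
\[
W_i=W_i\big((\tau_i+\xi_i)\wedge\theta\big),\qquad Z_i=\zeta_iW_i .
\]
At ages $a\le\xi_i$ before $\theta$ we have $\omega_i\ge e^{\xi_ia/4}$. By \eqref{bracket}, conditionally on the past at time $\tau_i$,
\begin{equation}\label{W2}
\EE W_i=1,\qquad\EE\big[\big(W_i-W_i((\tau_i+a)\wedge\theta)\big)^2\big]\le Ce^{-\xi_ia/4}\quad(0\le a\le\xi_i),
\end{equation}
with $C$ independent of $M$.

\begin{lemma}[Clone sizes]\label{lem:sizes}
W.h.p.\ no living clone reaches age $10\ell$ by time $\theta$, and the following hold for all $t\le\theta$.
\begin{itemize}
\item[(a)] Ordinary clones have $z_i(t)\le N^{-1/2}$. The other clones have $W_i\le\ell^5$.
\item[(b)] $\sum|z_i(t)-W_i\omega_i(t)/N|\le N^{-1/6}$, where the sum is over the minor and giant clones born in $[t^-,t]$.
\item[(c)] The distribution function of $\sum z_i(t)\delta_{(\tau_i,x_i)}$, summed over the ordinary clones founded by recombinants, is uniformly within $N^{-1/30}$ of that of the measure
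\[
rK(s,t)\,G(x-t-X(s))\,\mathbf 1_{\{-2\ell\le x-s-X(s)\le2\ell/3\}}\,ds\,dx,\qquad t^-\le s\le t .
\]
\item[(d)] For $t\le10\ell$, the sums $\sum z_i(t)$ and $\sum z_i(t)(x_i-t)$ over the initial clones are within $N^{-1/30}$ of $p(t)$ and $p(t)\beta(t)$. Here $p,\beta$ are as in case {\rm(I)}, with $u_0$ the initial empirical measure.
\end{itemize}
\end{lemma}

\begin{proof}
All processes are stopped at $\theta$. The expected number of clones is $N^{1+o(1)}$, so events of probability $O(N^{-2})$ per clone can be discarded. By (H1), the growth rate of clone $i$ at age $a$ is $\xi_i-a+O(1)$. At age $10\ell$ we thus have $\omega_i\le N^{-50}$. Survival to this age requires $W_i(\cdot)\ge N^{50}$, which has probability at most $N^{-50}$.

(a) Put $\bar\omega_i(t)=\omega_i(t)/\min_{[\tau_i,t]}\omega_i\ge1$. Then $Nz_i/\bar\omega_i$ is a supermartingale with jumps at most $1$. Until it reaches $\ell^5$, its bracket is at most $C\ell^7$. By Freedman's inequality,
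\begin{equation}\label{crude}
Nz_i\le\ell^5\bar\omega_i
\end{equation}
except with probability $2e^{-c\ell^3}$. For an ordinary clone, $\bar\omega_i\le e^{(2\ell/3+O(1))^2/2}=N^{4/9+o(1)}$. For another clone, $\omega_i$ increases up to age $\xi_i-C$, decreases after age $\xi_i+C$, and exceeds $1$ in between. Hence $\bar\omega_i=\max(\omega_i,1)$. This proves (a).

(b) Put $\omega^0(a)=e^{\xi_ia-a^2/2}$, so that $\omega_i=\omega^0e^{O(\ell)}$. Let $a\in[0,2\xi_i]$ be an integer. On the smallest interval of ages that contains $\xi_i$ and $[a,a+1]$, we have $\omega_i\ge\omega^0(a)e^{-O(\ell)}$. Stop also when \eqref{crude} fails. On this interval, the jumps and the bracket of $W_i(\cdot)$ are then at most $e^{O(\ell)}/\omega^0(a)$. By Freedman's inequality, its oscillation there is at most $e^{O(\ell)}\omega^0(a)^{-1/2}$, except with probability $O(N^{-3})$. At ages larger than $2\xi_i$, both $Nz_i$ and $W_i\omega_i$ are at most $e^{O(\ell)}$. Altogether,
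\[
|Nz_i(t)-W_i\omega_i(t)|\le e^{O(\ell)}\big(1+\omega_i(t)^{1/2}\big).
\]
By Lemma~\ref{lem:births} and \eqref{omega}, the sum in (b) has at most $2N^{3/5}$ terms, and $\sum\omega_i(t)/N\le e^{O(\ell)}$. The Cauchy--Schwarz inequality bounds it by $N^{-1/5+o(1)}$.

(c) Fix $t,\tau,y$. Consider the ordinary recombinant clones with $t^-\le\tau_i\le\tau$, $\xi_i\ge-2\ell$ and $x_i\le\bar x(t^-)+y$. For $v\in[t^-,t]$, give them the adapted weights
\[
\varphi_i(v)=\exp\Big(\int_v^t\big(x_i-v'-r-X(t^-)\big)dv'+\int_{t^-}^v\big(X-X(t^-)\big)\Big).
\]
We have $\varphi_i'/\varphi_i=-(x_i-\bar x-r)$. So $\sum\varphi_i(v)z_i(v)$, minus the compensator of the births, is a martingale. Since $\varphi_i\le N^{4/9+o(1)}$, it has jumps at most $N^{-5/9+o(1)}$ and bracket at most $N^{-1/9+o(1)}$. It therefore stays below $N^{-1/25}$ in absolute value, except with probability $e^{-N^c}$.

On $\{t\le\theta\}$, all the weights at time $t$ are equal to the same number $\exp\int_{t^-}^t(X-X(t^-))=e^{O(\ell)}$. We divide by this number. By \eqref{growth} and the identity $e^{\xi a-a^2/2}G(\xi)=G(\xi-a)$, the compensator becomes the distribution function announced in (c).

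It remains to make the bound uniform. We take a union bound over $(t,\tau,y)$ in a grid of mesh $1/N$, with $|y|\le20\ell$. The deterministic expression is Lipschitz in $(t,\tau,y)$ with constant $N^{o(1)}$. The empirical one is monotone in $\tau$ and $y$. Finally, w.h.p.\ at most $\ell^4$ events occur between two consecutive grid times. This gives (c).

(d) The proof is the same, with the weights $\varphi_i$ and $x_i\varphi_i$ on the initial clones.
\end{proof}

Let $\mathcal E$ be the event that the conclusions of Lemmas~\ref{lem:births} and~\ref{lem:sizes} hold and that $Z_j\le M$ for all giants born before $\theta$. By \eqref{W2}, a giant has $Z_j>M$ with conditional probability at most $\min(1,C\zeta_j^2/M^2)$. Integrating against \eqref{intensity} gives
\begin{equation}\label{goodevent}
\PP(\mathcal E)\ge1-C/M-o(1),
\end{equation}
with $C$ independent of $M$.

\subsection{The mean fitness follows the scalar equation}
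Call a time $t$ \emph{quiet} if it lies in none of the intervals $[t_j-\sqrt\ell,\,t_j+\ell^2]$, $j\ge0$. Besides (H1), consider the conditions
\begin{align}
X(s)&\le X(t)+r-\delta&&\text{if }|t-t_j|\ge A\text{ for all }j\ge0,\tag{H2}\\
|X(s)-X(t)|&\le\ell^{-2}&&\text{if $t$ is quiet},\tag{H3}
\end{align}
both for $t^-\le s\le t$. Put $X_0=X$, and let $X_0^*$ solve \eqref{volterra} for the initial empirical measure. For $j\ge1$, put $X_j(t)=X(t_j+t)-X(\tau_j)$, and let $X_j^*$ solve \eqref{passage} with $w=Z_j$.

\begin{proposition}\label{prop:track}
On $\mathcal E$, for large $N$, we have $\theta=T$, and {\rm(H1)--(H3)} hold on $[0,T]$. Moreover, for every $j\ge0$,
\begin{equation}\label{track}
|X_j(t)-X_j^*(t)|\le e^{-c\sqrt\ell}\quad\text{for }|t|\le\ell^3/2\quad(t\ge0\text{ if }j=0).
\end{equation}
\end{proposition}

\begin{proof}
The argument is pathwise. The jumps of $X$ are $O(\ell/N)$. It is therefore enough to assume (H1)--(H3) before a time $t\le\theta$, and to prove that they hold at time $t$ with room to spare.

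\emph{Step 1: an approximate equation.} Conditions (H1) and (H2) give $K(s,t)\le Ce^{-\delta(t-s)}$ for $t^-\le s\le t$. If $t$ is quiet, (H3) gives $K(s,t)\le Ce^{-r(t-s)}$. Thus a minor clone satisfies
\begin{equation}\label{minor}
\omega_i(t)\le Ce^{(\xi_i-\delta)^2/2}\ \text{ always},\qquad\omega_i(t)\le CN\zeta_i\ \text{ if $t$ is quiet}.
\end{equation}
Define $\nu_t,m,Y,D,\Theta$ as in Subsection~\ref{sub:diss}, with lower limit $t^-$. For $t\le10\ell$, let $p,\beta$ be as in Lemma~\ref{lem:sizes}(d). For $t\in[\tau_j,\tau_j+10\ell]$ with $j\ge1$, let $p=W_j\omega_j(t)/N$ and $\beta=x_j-t$. At all other times let $p=0$.

We now insert Lemma~\ref{lem:sizes} in the identities $\sum z_i=1$ and $\sum z_i(x_i-\bar x)=0$. Up to errors $O(N^{-1/40})$, we obtain
\begin{equation}\label{exact}
\begin{aligned}
m+p&=1-\sum_{\text{minor}}z_i+R_0,\\
mD&=p(\beta-X)+\sum_{\text{minor}}z_i(x_i-\bar x)-R_1 .
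\end{aligned}
\end{equation}
The terms $R_0$ and $R_1$ come from the truncation at $\xi=2\ell/3$:
\[
R_n(t)=r\int_{t^-}^tK(s,t)\int_{2\ell/3-(t-s)}^\infty\big(y+X(s)-X(t)\big)^nG(y)\,dy\,ds .
\]
They are $O(e^{-2\delta\ell/3})$, and $O(e^{-2r\ell/3})$ at quiet times. By \eqref{minor} and Lemma~\ref{lem:births},
\begin{equation}\label{approx}
m+p=1+O(\rho),\qquad mD=p(\beta-X)+O(\rho).
\end{equation}
Here we may take $\rho=\ell^6P(t)\le\ell^{-14}$ at quiet times, and $\rho=e^{-c\ell}$ within $\ell^3$ of any $\tau_j$. Every time is of at least one of these two kinds. In the same way, the non-giant recombinant clones born before any time $\tau\in[t^-,t]$ have total frequency
\begin{equation}\label{ages}
r\int_{t^-}^\tau K(s,t)\,ds+O(\rho).
\end{equation}
The boundary term in $mY'$ is $O(e^{-10\delta\ell})$, and $O(e^{-10r\ell})$ at quiet times. We now go through the successive stages, starting with Step 3 for $j=0$.

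\emph{Step 2: quiet times.} Consider a quiet interval that starts at $t_{j-1}+\ell^2$. Step 4 shows that $\Theta$, $D$ and $Y'$ are $O(e^{-c\ell})$ during the preceding $10\ell$ units of time. On the interval, \eqref{omega} and (H3) give $p(1+|\beta-X|)\le e^{-c\ell}$. So $m\ge1/2$ and $|D|\le C\ell^{-14}$. By \eqref{diss}, $\Theta\le C\ell^{-28}$ and $|Y'|\le C\ell^{-14}$. Hence $X=Y+D$ oscillates by $O(\ell^{-13})$ on $[t^-,t]$, which improves (H1)--(H3).

Within $\ell^3$ of the next birth time $\tau_j$ we have $|D|\le e^{-c\ell}$. So \eqref{diss} gives $\Theta+|Y'|\le e^{-c\ell}$ after a delay $\ell^2$. Therefore
\begin{equation}\label{before}
|X_j(t)|\le e^{-c\ell}\quad\text{for }-2\ell^3/3\le t\le-\sqrt\ell .
\end{equation}

\emph{Step 3: the passage.} Let $j\ge1$, and take $t_j$ as the origin of time. Let $\tilde X$ be equal to $X_j$ after the birth of the giant, and to $0$ before. By \eqref{omega}, $p$ and $\beta-X(\tau_j)$ are exactly the functions of case (II) for $\tilde X$, with $w=Z_j$. So \eqref{approx} and \eqref{before} give
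\[
\tilde X=\Phi\tilde X+O(e^{-c\ell})\quad\text{for }|t|\le\sqrt\ell .
\]
The hypotheses of \eqref{lip} hold with constants that do not depend on $N$. For $X_j^*$ this is Proposition~\ref{prop:uniform}. For $\tilde X$ it follows from Step 1, the bound on $\beta p$ coming from the approximate equation itself. Also $\int_{-\infty}^{-\sqrt\ell}|\tilde X-X_j^*|\le e^{-c\ell}$. Gronwall's lemma gives
\[
|X_j-X_j^*|\le e^{-c\ell+C\sqrt\ell}\quad\text{for }|t|\le\sqrt\ell .
\]
For $j=0$ the same argument applies on $[0,\sqrt\ell]$, with $\tilde X=X$.

\emph{Step 4: relaxation.} We keep this origin of time and, for $j\ge1$, subtract $X(\tau_j)$ from $X$ and $Y$. Let $b$ be the limit of $X_j^*$. Step 3, Proposition~\ref{prop:uniform}(c) and the bound on $K$ give $\Theta+|Y-b|\le e^{-c\sqrt\ell}$ at $t=\sqrt\ell$. For $\sqrt\ell\le t\le2\ell^3/3$, (H1) gives $p\le Ce^{Ct-t^2/2}$. Hence $m\ge1/2$ and $|D|\le e^{-c\ell}$. By (H2) and \eqref{diss},
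\[
\Theta+|Y'|\le e^{-c\sqrt\ell}e^{-\delta(t-\sqrt\ell)}+e^{-c\ell}.
\]
So $|X_j-b|\le e^{-c\sqrt\ell}$ on this interval, and $\Theta$, $D$, $Y'$ are $O(e^{-c\ell})$ for $t\ge\ell^2/2$.

Together with \eqref{before} and Step 3, this proves \eqref{track} up to the current time. By Proposition~\ref{prop:uniform}(a) and (b), conditions (H1) and (H2) then hold at non-quiet times with $2B/3+o(1)$ and $3\delta-o(1)$ in place of $B$ and $\delta$. This closes the argument.
\end{proof}

\subsection{The sizes of the giants}

\begin{lemma}\label{lem:poisson}
On an enlarged probability space there are independent standard exponential variables $\mathcal W_j$, independent of the births, with the following property. For each $\eps>0$, $\max_{\zeta_j>\eps}|W_j-\mathcal W_j|\to0$ in probability on $\mathcal E$.
\end{lemma}

\begin{proof}
The number of giants with $\zeta_j>\eps$ is tight. Consider one of them, at ages at most $1$. On $\mathcal E$, all fitter individuals belong to minor clones, whose total frequency is at most $e^{-c\ell}$. So the death rate per capita of the clone is at most $r+\gamma+1$, and its birth rate is $\xi_j+O(1)$.

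Let $\mathcal Y_j$ be an independent Yule process of rate $1$. As long as these bounds on the rates hold, we can couple $Nz_j(\tau_j+a/\xi_j)$ with $\mathcal Y_j(a)$. For fixed $a_0$, the coupling fails before $a_0$ with probability $O(e^{a_0}/\ell)$. Moreover $\omega_j(\tau_j+a_0/\xi_j)\to e^{a_0}$. The limit $\mathcal W_j=\lim_{a\to\infty}e^{-a}\mathcal Y_j(a)$ is a standard exponential variable. We conclude by \eqref{W2}, letting $N\to\infty$ and then $a_0\to\infty$.
\end{proof}

By \eqref{intensity}, the points $(\tau_j/T_N,\zeta_j,\mathcal W_j)$ with $\zeta_j>\eps$ converge to a Poisson process of intensity $dt\,\zeta^{-2}d\zeta\,e^{-y}dy$. The image of $\zeta^{-2}d\zeta\,e^{-y}dy$ on $(0,\infty)^2$ under $(\zeta,y)\mapsto\zeta y$ is $w^{-2}dw$.

\subsection{The genealogy}
We prove Theorem~\ref{th:genealogy}. Condition on the whole history, except for the sample and for the parents that supply the neutral genes in rule (R). Assume that $\mathcal E$ holds. We may sample with replacement, at the cost of an error $O(k^2/N)$.

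A lineage is then described by a Markov chain that runs backward in time. From time $t$, it \emph{visits} clone $i$ with probability $z_i(t)$, and it restarts from time $\tau_i$. It stops when it visits an initial clone. Two lineages merge only inside a clone. If they visit the same clone $i$, they merge between the times $\tau_i$ and $\tau_i+10\ell$. We can thus build the genealogy from $k$ independent chains started at $T$, each block following the chain of its smallest element.

By \eqref{ages}, there is $c>0$ such that each step, with probability at least $1/2$, stops the chain or goes back in time by at least $c$. Hence a chain makes on average at most $C$ steps from any time interval of length one.

\emph{Ordinary and minor clones cause no merger.} Let $\chi_i$ be the probability that a chain visits clone $i$. Then $\sum\chi_i\le CT$ and $\chi_i\le C\ell\sup_tz_i(t)$. By Lemma~\ref{lem:sizes}, ordinary clones have $\chi_i\le C\ell N^{-1/2}$, and minor clones have
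\[
\chi_i\le C\ell N^{-1/6}+C\ell^6\sup_t\omega_i(t)/N .
\]
Using \eqref{minor} and Lemma~\ref{lem:births}(ii) and (iii), we get
\[
\sum_{i\text{ not giant}}\chi_i^2\le C\ell N^{-1/6}T+C\ell^{12}\big(\ell^{-49}+e^{-\delta\ell}\big)\longrightarrow0 .
\]
So w.h.p.\ no two chains visit the same non-giant clone.

\emph{Giant $j$ is visited with probability close to $h(Z_j)$.} Let $g$ solve \eqref{g} with $w=Z_j$. For $\tau_j\le t\le t_j+\ell^2$, put
\[
d(t)=z_j(t)+\sum_{i\ne j}z_i(t)\,g(\tau_i-t_j)-g(t-t_j).
\]
By \eqref{track} and Lemma~\ref{lem:sizes}(b), $z_j$ and $K$ agree with the functions $p$ and $K$ of $X_j^*$, shifted by $t_j$, up to $O(e^{-c\sqrt\ell})$. The function $g$ has bounded variation by \eqref{gbounds}. So \eqref{ages} and \eqref{g} give $|d(t)|\le e^{-c\sqrt\ell}$.

Follow a chain from its first time below $t_j+\ell^2$, until it visits the giant or passes below $\tau_j$. This takes on average $O(\ell^2)$ steps. Consider the process that equals $1$ once the giant has been visited, and $g(t-t_j)$ before that, where $t$ is the current time of the chain. Its mean increment in one step is $d(t)$. It starts from $h(Z_j)+O(e^{-c\ell})$, because no step is longer than $10\ell$. If the giant is missed, it ends at $O(e^{-c\ell})$. By optional stopping, the giant is visited with probability
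\[
h(Z_j)+O(e^{-c\sqrt\ell}),
\]
whatever the chain did before it passed below $t_j+\ell^2$.

\emph{Conclusion.} There are at most $\ell^{51}$ giants. Up to an error $o(1)$ in total variation, the events ``chain number $n$ visits giant $j$'' are therefore independent, with probabilities $h(Z_j)$. By Lemma~\ref{lem:births}(i), no giant is alive at the finitely many times at which we observe the partition. At these times, $\Pi^N$ is thus obtained by marking each block with probability $h(Z_j)$ at each giant, and merging the marked blocks.

We have $h(w)\le Cw$. By \eqref{second} and \eqref{W2}, the giants with $\zeta_j\le\eps$ cause a merger with probability at most $Ck^2\eps+o(1)$. For the other giants, we use Lemma~\ref{lem:poisson} and the continuity of $h$. We let $N\to\infty$, then $\eps\to0$, and then $M\to\infty$ in \eqref{goodevent}. The limit is the Poisson construction with marking probabilities $h(w)$ at intensity $ds\,w^{-2}dw$. By \eqref{Lambda}, this is the $\Lambda$-coalescent. \qed

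\subsection{Shape, speed and fluctuations}
We prove Theorem~\ref{th:speed}. Take $t_*$ larger than the times under consideration, and work on $\mathcal E$. Let $\mathcal C$ be the set of times in $[0,T]$ at distance at least $\ell^3/3$ from all $t_j$, $j\ge0$. By Lemma~\ref{lem:births}(i), the times $tT_N$ that we consider belong to $\mathcal C$. At such a time, Lemma~\ref{lem:sizes}(c), \eqref{approx} and (H3) show that the centered empirical distribution is within $O(\ell^{-2})$ of the Gaussian law. This proves the first assertion.

By Proposition~\ref{prop:track} and its proof, $Y$ changes by $S(Z_j)+O(e^{-c\sqrt\ell})$ across the gap of $\mathcal C$ around $t_j$, $j\ge1$. At the first point of $\mathcal C$ it equals $b_N+o(1)$. It remains to integrate $Y'$ over $\mathcal C$.

Let $t\in\mathcal C$. On $[t^-,t]$ we have $p=0$ and $|D|+|1-m|\le C\ell^6P(t)$. At the start of each component of $\mathcal C$ we have $\Theta\le e^{-c\ell}$. Let $\Omega(t)$ be the oscillation of $X$ on $[t^-,t]$. By \eqref{diss},
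\[
\Omega(t)\le C\ell^7P(t)+C\int_{t^-}^t\Theta .
\]
Using \eqref{diss} again, together with Lemma~\ref{lem:births}(ii), we find
\begin{equation}\label{L2}
\int_{\mathcal C}\Theta\le C\ell^{-36},\qquad\int_{\mathcal C}\Omega^2\le C\ell^{-34}.
\end{equation}
We now return to \eqref{exact}. We have $K(s,t)=e^{-r(t-s)}(1+O(\ell\Omega))$ and $x_i-\bar x(t)=r-t+t_i+O(\Omega)$. Also $\int_\R e^{-ra}G(2\ell/3-a)\,da=e^{r^2/2-2r\ell/3}$. With \eqref{omega}, Lemma~\ref{lem:sizes}(b) and \eqref{diss}, this gives
\[
Y'=J+O\big(\Theta+\ell^{12}P^2+\ell^7P\Omega\big)\quad\text{on }\mathcal C,
\]
where
\[
J(t)=\sum_{i\text{ minor},\ t^-\le\tau_i\le t}Z_i\,(r-t+t_i)\,G(t-t_i)-r^2e^{r^2/2-2r\ell/3}.
\]
The integral of the error over $\mathcal C$ tends to zero, by \eqref{L2} and Lemma~\ref{lem:births}(ii). The integral of $|J|$ outside $\mathcal C$ tends to zero by Lemma~\ref{lem:births}(iii). Each minor clone contributes $rZ_i(1+O(N^{-c}))$ to $\int J$, except those born in the last $10\ell$ units of time, which contribute $O(\ell^5P)$ in total. Hence
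\begin{equation}\label{position}
X(tT_N)=b_N+\sum_{\text{giant}}S(Z_j)+r\sum_{\text{minor}}Z_i-r^2e^{r^2/2-2r\ell/3}\,tT_N+o(1),
\end{equation}
where both sums are over the births before $tT_N$.

Fix $\eps\in(0,1)$, and let $\xi_\eps>r$ solve $\zeta(\xi_\eps)=\eps$. For the giants with $\zeta_j\le\eps$ we replace $S(Z_j)$ by $rZ_j$. The error is at most $C\sum_{\zeta_j\le\eps}Z_j^2$, which has mean $O(\eps)$ by \eqref{second} and \eqref{W2}.

Next, consider the sum of the $Z_i$ over the births before $tT_N\wedge\theta$ with $2\ell/3<\xi_i\le\xi_\eps$. By \eqref{intensity}, its compensator is
\[
re^{r^2/2}\big(e^{-2r\ell/3}-e^{-r\xi_\eps}\big)(tT_N\wedge\theta).
\]
The difference between the two is the terminal value of a martingale. By \eqref{bracket}, the computation leading to \eqref{W2}, and \eqref{second}, its second moment is $O(\eps)$. After substitution in \eqref{position}, the terms in $e^{-2r\ell/3}$ cancel. Finally, $\xi_\eps=r+\ell-\ell^{-1}\log(r\sqrt{2\pi}/\eps)+O(\ell^{-3})$, so that
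\[
r^2e^{r^2/2-r\xi_\eps}\,T_N=\ell+r\log(r\sqrt{2\pi}/\eps)+o(1).
\]
We have shown that, on $\mathcal E$,
\[
X(tT_N)-b_N+\ell t=\sum_{\zeta_j>\eps,\ \tau_j\le tT_N}S(Z_j)-rt\log\frac{r\sqrt{2\pi}}\eps,
\]
up to an error that tends to zero in probability as $N\to\infty$ and then $\eps\to0$.

By Lemma~\ref{lem:poisson} and the continuity of $S$, the right-hand side converges, as $N\to\infty$, to a compound Poisson process with drift. For a standard exponential variable $\mathcal W$, the variable $S(\zeta\mathcal W)\mathbf 1_{\{\zeta\mathcal W\le1\}}$ has mean $r\zeta+O(\zeta^2)$ and second moment $O(\zeta^2)$. Jumps with $\zeta\mathcal W>1$ occur at a finite rate. So these processes converge, as $\eps\to0$, to a L\'evy process without Gaussian part, whose jumps $S(w)$ have intensity $w^{-2}dw$. Letting $M\to\infty$ completes the proof. \qed

\section{Brief summary}\label{sec:summary}

With communal recombination in place of mutation, the replicator equation with linear fitness has a Gaussian solitary wave that attracts all compactly supported data. A population of $N$ individuals follows this wave, but the tail of its fitness distribution still controls the long-term evolution. About once every $T_N$ units of time, a single recombinant from the tail founds a clone that becomes a macroscopic part of the population. Its passage is deterministic and is described by \eqref{passage}. The clone shifts the wave by $S(w)$ and passes its neutral gene to a fraction $h(w)$ of the later population. These events give the L\'evy fluctuations of the mean fitness and the $\Lambda$-coalescent, on a time scale smaller than any power of $N$.

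\end{document}
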